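# Hamilton cycles in random graphs of minimum degree three: every density, in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that a random graph with $n$ vertices, $cn$ edges and minimum degree at least 3 is Hamiltonian with high probability for every $c\ge 3/2$. It follows that the 3-core of the random graph process is Hamiltonian at the moment it appears. The proof finds a Hamilton cycle in $O(n)$ time. It applies to a class of degree sequences defined by a log-concavity condition, which includes random regular graphs of every fixed degree at least 3.

## 1. Introduction

Let $G^{(k)}_{n,m}$ be uniform among graphs on $[n]$ with $m$ edges and minimum degree at least $k$. It is conjectured that $G^{(3)}_{n,cn}$ is Hamiltonian with high probability (whp) for every $c\ge3/2$ [4, 12]. The best previous results are as follows.

* **Existence.** The case $c=3/2$ is the random cubic graph, settled by Robinson and Wormald [22]. The conjecture was proved for $c\ge64$ by Bollobás, Cooper, Fenner and Frieze [6], for $c\ge10$ by Frieze [11], and for $c>2.662\ldots$ by Anastos and Frieze [3]. Anastos found a 2-factor for all $c>3/2$ [1], and settled minimum degree $k\ge4$ [2].
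* **Cores.** The first nonempty $k$-core of the random graph process is whp Hamiltonian for $k\ge15$ by Krivelevich, Lubetzky and Sudakov [19], and for $k\ge4$ by Anastos [2]. The first 3-core has $c\approx1.8$ and was left open.
* **Algorithms.** Frieze and Haber [13] find a Hamilton cycle in $G^{(3)}_{n,cn}$ in time $n^{1+o(1)}$ for sufficiently large $c$. Frieze [12] asks for $O(n\log n)$. For random regular graphs, the polynomial algorithm of [14] takes time $\Omega(n^3)$.
* **Given degrees.** The general results require large average degree [10] or minimum degree at least 4 [16]. A minimum degree condition alone is not enough, even when the degrees are bounded [10].

Let $\mathbf d=(d_1,\dots,d_n)$ have even sum, with $3\le d_i\le\log n$. Let $G(\mathbf d)$ be a uniform simple graph with these degrees. Assume that the degree $D_n$ of a uniform vertex converges in distribution to $D$, and that $\mathbb ED_n^2\to\mathbb ED^2<\infty$. Put
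$$g(x)=\mathbb Ex^D,\qquad f(x)=(1-x)g'''(x).$$

**Theorem 1.** *For every $\varepsilon>0$ there is a randomized linear-time algorithm with the following property. If*
$$(\log f)''<0\quad\text{on }(0,1),\tag{1}$$
*then it finds a Hamilton cycle in $G(\mathbf d)$ with probability $1-O(n^{-1+\varepsilon})$.*

Condition (1) holds whenever $g'''$ is log-concave. Time is measured on a RAM with $O(\log n)$-bit words.

**Corollary 2.** *Fix $k\ge3$, $C>0$ and $\varepsilon>0$.*

1. *Uniformly for $kn/2\le m\le Cn$, a Hamilton cycle of $G^{(k)}_{n,m}$ is found in $O(n)$ time with probability $1-O(n^{-1+\varepsilon})$.*
2. *The same holds for $G(\mathbf d)$ if all degrees lie in $\{k,k+1\}$. This includes random $k$-regular graphs.*
3. *Let $\tau$ be the first time at which the random graph process has a nonempty $k$-core. Whp the $k$-core is Hamiltonian at all times $t\in[\tau,\tau+n^{1-\varepsilon}]$. At any prescribed time $t\le Cn$, it is whp empty or Hamiltonian.*

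We do not prove Hamiltonicity of the 3-core simultaneously at all times $t\ge\tau$.

**Method.** The bound $2.662\ldots$ comes from the expansion of Pósa sets, and we use no Pósa rotations. We run a greedy algorithm that repairs its own conflicts, and stop it early. It leaves a system of paths and a smaller random graph. By an exact symmetry, the ends of the paths are attached to this graph by a uniformly random bijection. We use part of that bijection to complete a 2-factor, and the rest to merge its cycles.

The greedy rule descends from Karp and Sipser [17] and from [11]. Randomness left over by a greedy algorithm was exploited in [8, 13]. Log-concavity conditions for matchings appear in [5, 7]. The final pairing count is in the spirit of [9, 18].

## 2. Preliminaries

Fix a small constant $\delta>0$. Constants in exponents $O(\delta)$ are absolute. Other constants may depend on $\delta$ and $D$, and from now on $c$ denotes a positive constant that may change. We write polylog for $(\log n)^{O(1)}$. An event holds *quite surely* (q.s.) if it fails with probability $n^{-\omega(1)}$. We omit inessential rounding.

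A *configuration* is a uniform bijection from the $2m$ half-edges to the *positions* $1,\dots,2m$. Positions $2i-1$ and $2i$ form edge $i$. The resulting multigraph $G$ is simple with probability bounded below, because $\sum d_i^2=O(n)$ [15]. Randomly ordering and orienting the edges of $G(\mathbf d)$, and randomly numbering the half-edges at each vertex, gives a uniform simple configuration. So it suffices to prove
$$\mathbb P(G\text{ is simple and the algorithm fails})\le n^{-1+O(\delta)}.\tag{2}$$

The next two lemmas concern any configuration model with at most $n$ vertices, degrees $2\le d(v)\le\log n$, and $M$ half-edges. Let $M_3$ count the half-edges at vertices of degree at least 3. A *ring* is a component that is a cycle.

**Lemma 3.** *The probability that there is no ring is*
$$\pi=\prod_{\substack{M_3\le j<M\\ j\text{ even}}}\frac j{j+1}\ \ge\ \frac{M_3}{M}.$$

*Proof.* Insert the vertices of degree 2 one at a time. If $j$ half-edges are present, the new vertex can subdivide an edge in $j$ ways or form a loop in one way. There is no ring exactly when no insertion forms a loop. For the inequality, replace $j+1$ by $j+2$ and telescope. ∎

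For a vertex set $A$, put
$$\rho(A)=\frac1M\sum_{v\in A}d(v)(d(v)-1).$$
An *$(A,A')$-walk* is a non-backtracking walk whose interior vertices lie alternately in $A$ and $A'$, starting with either set.

Fix one or two pairs $(A,A')$ with $\rho(A)\rho(A')\le1-\gamma$. Fix also a forest $J$ of additional edges, possibly with additional vertices, whose components have at most six vertices. A *thin walk* is an edge of $J$ or an $(A,A')$-walk for one of the pairs. Single edges are thin, and so are subwalks and reversals of thin walks. The *ball* $B_r(v)$ is the union of all concatenations of at most $r$ thin walks starting at $v$.

**Lemma 4.** *Let $L=(\gamma^{-1}\log n)^{C_0}$, where $C_0$ is a large absolute constant. Suppose $M\ge n^{9/10}$, $r\ge1$ and $L^r\le n^{1/10}$.*

*(a) With probability $1-O(n^{-9})$, every $B_1(v)$ has at most $L$ vertices and at most $L$ edges. Every $B_i(v)$ then has at most $L^i$ of each.*

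*(b) For fixed $v$ and $i\in\{1,2\}$, the probability that (a) holds and $B_r(v)$ contains at least $i$ cycles is at most $(L^{3r}/M)^i$.*

*Proof.* (a) Fix $v$ and a pair $(A,A')$. We expose the pairing in epochs. Initially only $v$ is seen. An epoch begins by placing an $A$-token and an $A'$-token on every unpaired half-edge of a seen vertex.

At each step, pair a half-edge that carries a token, and remove its tokens. If its partner belongs to a seen vertex, call this a *collision* and begin a new epoch. Otherwise we see a new vertex $w$. If $w\in A$, an $A$-token produces $A'$-tokens on the other half-edges of $w$. The symmetric rule applies to $A'$-tokens. The vertices found in the last epoch form pendant trees, so once no token remains, all $(A,A')$-walks from $v$ are exposed.

Give the two kinds of token weights $1+\rho(A)$ and $1+\rho(A')$. We have
$$-(1+\rho(A))+\rho(A)(1+\rho(A'))\le-\gamma,$$
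and symmetrically. Hence, within an epoch and during the first $n^{1/10}$ steps, the total weight has drift at most $-\gamma/2$. Its increments are $O(\log^2n)$. By Azuma's inequality, an epoch beginning with $j$ seen vertices q.s. lasts at most $j\gamma^{-2}\log^7n$ steps.

Twenty collisions in the first $n^{1/10}$ steps have probability $O(n^{-13})$. A union bound over $v$ proves (a).

(b) Expose $B_r(v)$ one edge at a time. Whenever a vertex is met, regard its whole $J$-component as seen. Only a collision can increase the cycle rank, and it does so by one. Under (a) there are at most $L^r$ steps. Each of these is a collision with conditional probability $O(L^r\log n/M)$. ∎

## 3. The greedy reduction

### 3.1 Rounds

Each edge is *in*, *out* or *live*. Let $d(v)$ be the live degree of $v$. Its *demand* $b(v)$ is 2 minus its number of in-edges. A state is *valid* if:

* the in-edges contain no cycle;
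* the live graph has no ring;
* every vertex is either *finished* ($b=d=0$) or *active* ($1\le b<d$).

Initially all edges are live, which is valid. Let $V$ be the set of active vertices, and put
$$Y=\{v\in V:b=2\},\qquad Z=\{v\in V:b=1\},\qquad T=\{v\in V:d=b+1\}.$$
Let $H$ be the perfect matching on $Z$ that pairs the two ends of each path of in-edges. The quantities $M$, $M_3$ and $\rho$ refer to the live graph.

During a round we attach labels "in" and "out" to live edges. All the notation above refers to the start of the round. A vertex with an unlabelled live edge is *forced* in two cases. If it has $b(v)$ in-labels, its other edges must be out. If it has $d(v)-b(v)$ out-labels, its other edges must be in. A *conflict* occurs if either count is exceeded.

To *propagate* is to apply forced labels, one edge at a time, until no vertex is forced or a conflict occurs. Ties are always broken using positions, never vertex names.

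**A round.**

1. Label the first live edge out and propagate. If there is no conflict and the labels give a valid state, the round succeeds.
2. Otherwise, let $K$ consist of the labelled edges and, if there was no conflict, all rings of the unlabelled graph. Then $K$ is connected and $K\cup H$ contains a cycle. If it contains more than one, fail. If not, call the cycle $C$, erase the labels, and relabel as follows.
   * Label the edges of $C\cap K$ alternately, starting with out. There is one special case. If $C\subseteq K$ is odd, start at a vertex $v$ with $d(v)\ge3$, and start with in if $b(v)=2$. Such a vertex exists because the live graph has no ring.
   * Working outwards from $C$ through $K$, label the remaining live edges at each vertex $v$ of $K$ so that it has exactly $b(v)$ in-labels. Then propagate.

   The round succeeds if this produces no conflict and a valid state.

In a successful round, every edge that was ever labelled becomes in or out. If step 2 is used, every vertex of $K$ becomes finished.

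**Lemma 5.** *Define thin walks in the live graph using the pair $(Z,T)$ and $J=H$. Let $v$ be an end of the first live edge. If $B_5(v)$ contains at most one cycle, the round labels only edges of $B_5(v)$. It succeeds unless that cycle is a loop.*

*Proof.* A vertex forced by a single out-label lies in $T$ and emits in-labels. A vertex forced by a single in-label lies in $Z$ and emits out-labels. So step 1 stays in $B_1(v)$ up to and including the first edge that closes a cycle. It then stays in $B_2(v)$ up to and including an edge that closes a second cycle, so there is no such edge.

A new ring contains a vertex with a labelled edge. Its vertices without labelled edges had degree 2, and so lie in $Z\cap T$. Hence $K\subseteq B_3(v)$.

Every active vertex can accept one in-label and one out-label. The starting vertex of an odd cycle can accept its two equal labels. Thus $C\cap K$ is labelled without conflict, and it has an out-edge unless $C$ is a loop.

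Each subsequent edge reaches a vertex with no previous label, since otherwise $B_4(v)$ would contain a second cycle. So there is no conflict. A cycle of in-edges or a new ring would give a second cycle in $B_5(v)$. ∎

The algorithm begins with two stages.

**Stage 1.** Run rounds until $M\le n/\log^4n$. Call the live graph at this time $\Gamma$.

**Stage 2.** Replace $H$ by the dummy matching that pairs the vertices of $Z$ in numerical order, treating its edges as the paths of in-edges. Continue the rounds until $M\le n^{1-6\delta}$. This stage depends only on $\Gamma$ and its demands.

Both stages take $O(m)$ time. Each edge is labelled at most twice, and each adjacency list is scanned $O(1)$ times. Cycles of in-edges are detected by maintaining $H$. To detect rings, keep pointers between the two end half-edges of each maximal live path whose interior vertices have degree 2. A completed propagation labels all or none of such a path. When a vertex drops to degree 2, splice its two paths. A ring appears exactly when these paths coincide. Undoing step 1 costs no more than performing it.

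### 3.2 An exact symmetry

**Lemma 6.** *Suppose the first $t$ rounds succeed. Alter the configuration in either of the following ways.*

*(a) Rearrange the live half-edges among the live positions without creating a ring.*

*(b) In Stage 1, permute the in-half-edges of the vertices of $Z$ among their positions.*

*Then the first $t$ rounds give the same labels to the same positions.*

*Proof.* Call the vertices active after round $t$ *survivors*. Only their half-edges move. Compare the two runs step by step, assuming that they have agreed so far.

No label at a survivor is ever erased, since all vertices of $K$ become finished. Each survivor has the same final numbers of in-labels and out-labels in both configurations. These numbers leave it active. So in neither run is a survivor forced, in conflict, or on a cycle of in-edges.

Nor does a survivor lie on a ring of unlabelled edges. If it did, its two ring edges would be its final live edges, so its neighbours on the ring would be survivors. The whole ring would then be a ring of the final live graph.

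Thus all forced vertices, conflicts, cycles of in-edges and rings involve only non-survivors. The same is true of $K$, and of any in-path with both ends in $K$. These determine the next step, so the runs continue to agree. ∎

The *history* is the record of the half-edges and labels at all non-live positions. By (a), given the history, the live graph is a configuration model conditioned to have no ring.

At the end of Stage 1, call the positions of the in-half-edges of $Z$ *terminals*. The bijection from terminals to $Z$ is the *gluing*. By (a) and (b):

> **(G)** Given the history of Stage 1 apart from the gluing, $\Gamma$ is a configuration model conditioned to have no ring, and the gluing is uniform and independent of $\Gamma$.

### 3.3 Analysis of the rounds

A *switch* consists of two components $xay$ and $x'a'y'$ of the graph of in-edges, together with an edge $aa'$ of $G$. We call $x,x'$ its *first ends* and $y,y'$ its *second ends*, distinguishing them by position. To *throw* the switch is to replace $xa$ and $x'a'$ by $aa'$. Described in terms of terminals, the switches do not depend on the gluing.

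**Lemma 7.** *With probability $1-n^{-1+O(\delta)}$, either $G$ has a loop, or Stages 1 and 2 succeed and the following hold at the end of Stage 1.*

1. *$|Z|$ and $M_3$ are at least $n/\mathrm{polylog}$.*
2. *$\rho(Z)\rho(T)\le1-1/\mathrm{polylog}$ and $\rho(Y)\rho(V)\le1/2$.*
3. *There are at least $n^{1-\delta}/2$ disjoint switches.*

*Proof.* **Step 1: the predicted degrees.** Let $y_j$ $(j\ge3)$ and $z_j$ $(j\ge2)$ count the vertices of live degree $j$ in $Y$ and $Z$. Let $X_t$ be the vector of these counts after $t$ rounds. Start with $(\alpha,\beta,p)=(0,0,1)$. In each round put
$$\theta_0=\frac{2}{M(1-\rho(Z)\rho(T))},\qquad\theta_1=\rho(T)\theta_0,\qquad\theta=\theta_0+\theta_1,$$
and replace $(\alpha,\beta,p)$ by $(\alpha+p\theta_0,\ \beta+p\theta_1,\ p-p\theta)$. Thus $\alpha+\beta+p=1$. Step 2 will show inductively that $\theta$ is positive and small.

Let $g_n(x)=\mathbb Ex^{D_n}$ and $f_n=(1-x)g_n'''$. Define $\bar X_t$ by
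$$\bar y_j=\frac{np^jg_n^{(j)}(\alpha)}{j!},\qquad \bar z_j=\frac{n\beta p^jg_n^{(j+1)}(\alpha)}{j!}.$$
These are the expected counts when each half-edge is independently out, in or live with probabilities $\alpha,\beta,p$.

Call time $t$ *good* if, up to and including this time, all rounds have succeeded, $M>n^{1-6\delta}$, and $\|X-\bar X\|_1\le n^{2/3}$. Let $\bar f_n$ be the average of $f_n$ on $[\alpha,\alpha+p]$. At a good time, Taylor's formula gives the following, each with error at most $n^{0.7}$:
$$M\approx np^2\bar f_n,\qquad M\rho(T)\approx np^2f_n(\alpha),\qquad M\rho(Z)\approx np^2f_n(\alpha+p),\tag{3}$$
$$\sum_jjy_j\approx np\int_\alpha^{\alpha+p}(\alpha+p-x)g_n'''(x)\,dx,\qquad M\rho(Y)\approx np^2\int_\alpha^{\alpha+p}g_n'''(x)\,dx.\tag{4}$$
For (3), note that $M\rho(T)=2z_2+6y_3$ and $\sum_jj\bar z_j=n\beta p\int_\alpha^{\alpha+p}g_n'''$.

**Step 2: subcriticality.** We claim that at good times
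$$M=\Theta(np^2),\qquad M_3\ge cnp^3,\qquad\rho(Z)\rho(T)\le1-cp^2.\tag{5}$$

We have $j(j-1)(j-2)(1-x)x^{j-3}\le j^2$ on $[0,1]$. So $f_n\to f$ uniformly on $[0,1]$, where $f(1)=0$. All derivatives converge uniformly on compact subsets of $(0,1)$. In particular, (3) gives $p\ge cn^{-3\delta}$. Since $\rho(T)\le2$, we also have $\alpha\ge(1-p)/3$.

By (1) and Jensen's inequality, the average of $f$ on an interval strictly exceeds the geometric mean of its end values. For $p\ge1/4$, compactness therefore gives
$$\bar f_n\ge c,\qquad f_n(\alpha)f_n(\alpha+p)\le(1-c)\bar f_n^2.$$

While $1/4\le p\le1/2$ we have $\alpha\ge1/6$, so $y_3\ge cn$ and $\rho(T)\ge c$. A fixed fraction of the decrease in $p$ during this period goes to $\beta$. Thus, once $p\le1/4$, we have $\beta\ge c$. The interval $[\alpha,\alpha+p]=[\alpha,1-\beta]$ then lies in a fixed compact subset of $(0,1)$. There $f_n\ge c$ and $(\log f_n)''\le-c$, so
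$$\bar f_n\ge\exp\Big(\frac1p\int_\alpha^{\alpha+p}\log f_n\Big)\ge\sqrt{f_n(\alpha)f_n(\alpha+p)}\ e^{cp^2/12}.$$

With (3), this proves the first and third parts of (5). The second follows from (4), because $g_n'''$ is nondecreasing and $\alpha+p/2\ge1/3$. Note that $\theta=O(1/(np^4))$.

**Step 3: one round.** Condition on the history at a good time. Apply Lemma 4 with $\gamma=cp^2$, so that $L=n^{O(\delta)}$. The vertex in the first live position is independent of the pairing. By Lemma 3, conditioning on having no ring multiplies probabilities by at most $n^{O(\delta)}$.

Call the round *regular* if it succeeds and labels at most $L^5$ edges. By Lemma 5, the probability that it is irregular while $G$ has no loop is at most $n^{-2+O(\delta)}$. The sum over all rounds is $n^{-1+O(\delta)}$.

We compare the round with an ideal branching process that starts with two out-signals. Each signal independently hits $v$ with probability $d(v)/M$. An out-signal hitting $T$ produces $d(v)-1$ in-signals. An in-signal hitting $Z$ produces $d(v)-1$ out-signals. The expected numbers of out-hits and in-hits at $v$ are $d(v)\theta_0$ and $d(v)\theta_1$. The weight argument of Lemma 4 shows that sizes above $L$ contribute only $n^{-\omega(1)}$ to the expected size.

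Call an outcome of step 1 of the round *clean* if it labels at most $L$ edges and these form a forest together with $H$. Without the conditioning on rings, the outcome is clean and agrees with the ideal process with probability $1-n^{-1+O(\delta)}$.

If a clean outcome leaves no ring, then there was no ring before it, since propagation goes all the way round any ring it touches. So, under the conditioning, the probability of obtaining a given clean outcome and leaving no ring is its unconditioned probability multiplied by $\pi_{\rm after}/\pi_{\rm before}$. By Lemma 3, this ratio is $1+O(L\log n/M_3)$. Thus the actual round also agrees with the ideal process with probability $1-n^{-1+O(\delta)}$.

Count changes in regular rounds only. Up to errors $n^{-1+O(\delta)}$, we obtain
$$\mathbb E\Delta y_j=-j\theta y_j+(j+1)\theta_0y_{j+1},$$
$$\mathbb E\Delta z_j=-j\theta z_j+(j+1)(\theta_0z_{j+1}+\theta_1y_{j+1}).$$

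**Step 4: concentration.** Write these right-hand sides as $X_tQ_t$. The matrix $I+Q_t$ is nonnegative with row sums at most 1. The description of $\bar X_t$ by independent half-edges gives
$$\bar X_{t+1}=\bar X_t(I+Q_t)+O(n\theta^2\log^2n).$$

Stop at the first irregular round or the first time that is not good. Until then, $E_t=X_t-\bar X_t$ satisfies $E_{t+1}=E_t(I+Q_t)+\xi_t$. Set $\xi_t=0$ for an irregular round and after stopping. Then $\|\xi_t\|_1\le n^{O(\delta)}$, and the conditional mean of $\xi_t$ has norm at most $n^{-1+O(\delta)}$.

By Azuma's inequality, q.s. all the sums $S_t=\sum_{i<t}\xi_i$ have norm at most $n^{0.6}$. Now
$$E_{t+1}-S_{t+1}=(E_t-S_t)(I+Q_t)+S_tQ_t.$$
The norm of $Q_t$ is at most $2\theta\log n$. The values of $\theta$ sum to at most $\log(1/p)\le\log n$. Hence $\|E_t\|_1=O(n^{0.6}\log^2n)$. So, barring an irregular round, q.s. all times before the end of Stage 2 are good.

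At the end of Stage 1 we have $p=\Theta(\log^{-2}n)$. Then $z_2\ge cnp^2$, and $\rho(Y)=O(p)$ by (4). Also $\rho(V)\le\log n$. Together with (5), this proves assertions 1 and 2.

**Step 5: switches.** Consider the rounds of Stage 1 with $M\le2n/\log^4n$. Here $L$ is polylog, so there are at least $n/\mathrm{polylog}$ such rounds.

A round creates a switch if both initial signals hit degree-3 vertices of $Y$ and the four resulting signals hit $Y$. This has probability at least $cp^6$. Let $\Xi$ count the switches created in this way that still exist. They are disjoint. The expected number destroyed in a round is at most $4\Xi\theta\log n+n^{-1+O(\delta)}$.

Thus $\Xi$ has drift at least $1/\mathrm{polylog}$ whenever $\Xi\le n^{1-\delta}$, and its increments are at most polylog. Azuma's inequality, applied to every time interval, gives $\Xi\ge n^{1-\delta}/2$ q.s. at the end of Stage 1. ∎

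## 4. The reduced graph

From now on $V,Y,Z,T,M$ refer to $\Gamma$. We condition as in (G), on a history satisfying assertions 1–3 of Lemma 7.

Choose a maximal family of disjoint switches by scanning the edges in order. This takes linear time, does not depend on the gluing, and yields at least $n^{1-\delta}/4$ switches. Put
$$s=n^{1-2\delta},\qquad r=\sqrt{\log n},\qquad\eta=1/\sqrt{\log n}.$$
Let $J$ be the union of the first $s$ switches, each a tree with six vertices. Let $\Gamma^+=\Gamma\cup J$. Define thin walks using $J$ and the pairs $(Z,T)$ and $(Y,V)$. The parameter $L$ is now polylog.

**Lemma 8.** *With probability $1-n^{-1+o(1)}$, the graph $\Gamma^+$ has the following properties.*

* **(P1)** *Every $B_i(v)$ has at most $L^i$ vertices and at most $L^i$ edges. Every $B_r(v)$ contains at most one cycle.*
* **(P2)** *If every second interior vertex of a path lies in $Y\cup V(J)$, the path is a concatenation of $O(1)$ thin walks.*
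* **(P3)** *For $\log^2n\le j\le n^{1-\delta/2}$, every union $U$ of at most $j$ thin walks satisfies $e(U)-v(U)\le\eta j$.*

*Moreover, let $N_\circ$ count the vertices $v$ for which $B_r(v)$ contains a cycle. Then $\mathbb E[N_\circ\mathbf 1_{\rm(P1)}]\le n^{o(1)}$.*

*Proof.* By Lemma 3, we may drop the conditioning on rings at the cost of a polylog factor. Lemma 4, applied given the gluing, then proves (P1) and the last assertion. Below we may assume the size bound in (P1).

For (P2), call two switches *close* if a thin walk in $\Gamma$ joins an end of one to an end of the other. Given $\Gamma$, the expected number of sets of $\ell$ switches connected under this relation is
$$O\big(s^\ell(L/|Z|)^{\ell-1}\big)$$
for fixed $\ell$. This is at most $n^{-2}$ for $\ell=\lceil2/\delta\rceil+1$. Now cut a path as in (P2) at the vertices of $J$. Each part is an edge of $J$ or a $(Y,V)$-walk. So the switches it meets form a connected set, and there are $O(1)$ parts.

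For (P3), contract the middle edge of each switch, turning it into a star. This does not decrease $e(U)-v(U)$. Suppose $e(U)-v(U)\ge x$, where $x=\lceil\eta j\rceil$.

Start with the ends of the $j$ walks as isolated vertices, and traverse the walks in turn. Each new edge from a vertex already present begins an *ear*, which stops on next reaching a vertex already present. Each ear is thin and increases $e-v$ by one. Stop when $e-v=x$, which takes at most $3j$ ears.

Let $W$ consist of the ends of the walks and of these ears, and put $w=|W|\le8j$. Cutting the ears at $W$ gives $w+x$ edge-disjoint thin trails with ends in $W$. Each has length at most $L$.

We bound the expected number of such systems. Between two given vertices, the number of half-edge sequences describing an $(A,A')$-trail with $\ell$ interior vertices is at most $2M^\ell\log^3n$. Each pair of half-edges in the system costs a probability factor of at most $1/(M-18jL)$, and $(1-18jL/M)^{-L}\le2$. Each star edge costs at most $4/(|Z|-4s)$. Summing over lengths, a trail with prescribed ends contributes at most $\Lambda/n$, where $\Lambda$ is polylog. So the expected number of systems is at most
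$$\binom nw\frac{(w^2\Lambda/n)^{w+x}}{(w+x)!}\le(e^2\Lambda)^w\Big(\frac{e\Lambda w}{n}\Big)^x\le\exp\big(-cj\sqrt{\log n}\big).$$
Summing over $w$ and $j$ proves (P3). ∎

We never condition the gluing on (P1)–(P3). They serve only to guarantee that the searches below succeed.

## 5. Alternating trees

The *working graph* $G^*$ consists of $\Gamma$ and those switches of $J$ that have been attached so far. It inherits (P1)–(P3), and balls are now taken in $G^*$. It has no ring, and by (2) we may assume that it has no loop.

A vertex is *open* if it lies in $Z$ and is not an end of an attached switch. Put $b(v)=1$ for open vertices and $b(v)=2$ for all others. Every vertex has degree at least $b(v)+1$ in $G^*$.

A *partial factor* is an acyclic spanning subgraph $F\subseteq G^*$ with $d_F\le b$. Its components are paths, called *pieces*. By (P2), each piece is a concatenation of $O(1)$ thin walks. A vertex is *deficient* if $d_F(v)<b(v)$. The *deficiency* of $F$ is the even number $\sum_v(b(v)-d_F(v))$. To *flip* a set of edges is to take its symmetric difference with $F$.

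An *arrow* is an edge of $G^*\setminus F$ with a direction. Every vertex is the tail of at least one arrow, and every deficient vertex is the tail of at least two.

A *search* grows trees from deficient roots in distinct pieces. These pieces are marked, and each tree starts with one pending arrow out of its root. In each *generation* we follow every pending arrow. An arrow with head $w$ is followed in this way.

1. If the piece of $w$ is marked, the arrow *dies*.
2. Otherwise mark that piece and add the arrow to the tree. If $w$ is deficient, the tree is *complete* and stops growing.
3. If $w$ is not deficient, consider all arrows out of its $F$-neighbours. If there is just one, follow it immediately. If there are more, keep two as pending for the next generation. In either case, add to the tree the $F$-edges from $w$ to the tails used.

Suppose there is just one arrow in step 3. Then $w$ is open, and its $F$-neighbour lies in $T$. Edges at open vertices belong to $\Gamma$. So the *chain* produced by one pending arrow in one generation is a $(Z,T)$-walk together with at most three further edges.

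Paths from the root alternate and enter each piece at most once, so flipping one creates no cycle. In a complete tree, flipping the path to the deficient head reduces the deficiency by 2.

An *exit* is an open, non-deficient head of an arrow of the tree. Flipping the path to an exit gives the root one more edge and raises the degree of the exit to 2.

A head in a tree is never the tail of an arrow that is followed. Hence a dead arrow is never an edge of a tree. Each edge accounts for at most two dead arrows.

Put $q=\lceil\log^{1/3}n\rceil$. Call a tree *started* if, after $q$ generations, it is complete or has at least $2^{q-2}$ pending arrows.

**Lemma 9.** *Let $u$ be deficient. In time $n^{o(1)}$ we can find a started tree whose pieces lie in $B_r(u)$. This may require first changing $F$ inside $B_r(u)$, moving one unit of deficiency from $u$ to a neighbour, which becomes the root.*

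*Proof.* Run a separate search for $q$ generations from each arrow out of $u$. Each search, with its pieces, lies in $B_{O(q)}(u)\subseteq B_r(u)$.

Every dead edge closes a cycle. By (P1), each search therefore has at most one dead edge, and so at most two dead arrows. Consequently it is started unless its first chain dies or both chains of its second generation die.

Suppose no search is started. Then all of them contain the unique cycle $C$ of $B_r(u)$. Every arrow out of $u$ lies on $C$. Otherwise it would be a bridge of $B_r(u)$. Its own search would place $C$ on the far side of that bridge, and the search from another arrow would place $C$ on the near side.

So $u$ has exactly two arrows $e_1,e_2$, both on $C$. In the search from $e_1$, the edge $e_2$ can occur only as a dead arrow into $u$. It is then the only dead arrow, so the first chain dies and is $C$ itself. Similarly, the first chain from $e_2$ is $C$ reversed.

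Thus every vertex of $C-u$ is open and has exactly one $F$-edge and one arrow. Since $C$ is not a ring, $u$ has an $F$-edge $uu'$, with $u'\notin C$. As $u$ is deficient, $b(u)=2$ and $d_F(u)=1$.

Flip $C$ and delete $uu'$. This gives a partial factor in which the deficiency has moved to $u'$. The unique cycle of $B_r(u')$ is $C$, which avoids $u'$. By the argument just given, some search from $u'$ is started. ∎

**Lemma 10.** *Suppose we have $k\le n^{1-2\delta}$ started trees on disjoint sets of pieces. Suppose also that a set $\mathcal U$ of at most polylog other pieces is marked in advance. In time $n^{1-\delta+o(1)}$ we can extend some of the trees, on disjoint sets of pieces outside $\mathcal U$, so that:*

* *at least $kn^{-o(1)}$ trees are retained, and at least $\min(k,2)$;*
* *each retained tree is complete or has at least $n^{1-\delta-o(1)}/k$ exits;*
* *all paths from the roots have length at most polylog.*

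*Proof.* Before each generation, every incomplete tree will have exactly $\nu$ pending arrows. Initially we trim them to $\nu=2^{q-2}$.

After a generation, discard and unmark each incomplete tree in which more than $\nu/4$ chains died. Each remaining incomplete tree has at least $\lceil3\nu/2\rceil$ new pending arrows, and we keep exactly this many. Stop when $k\nu\ge n^{1-\delta}$. There are $O(\log n)$ generations, which gives the bounds on time and length.

Consider a generation with $k'$ current trees, in which $N$ arrows die. Let $U$ be the union of the trees, these dead edges, and the pieces they hit. Each tree has used $O(\nu)$ chains so far. So $U$ is a union of $O(k'\nu)$ thin walks.

Without the dead edges, $U$ has at most $k'+|\mathcal U|$ components. By (P3),
$$N/2-k'-|\mathcal U|\le e(U)-v(U)\le O(\eta k'\nu).$$
Since $\nu$ exceeds every fixed power of $\log n$, we get $N=O(\eta k'\nu)$. So only an $O(\eta)$ fraction of the trees is discarded.

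This fraction is less than $1/2$, so the number of trees never falls below $\min(k,2)$. Overall, a fraction $(1-O(\eta))^{O(\log n)}=n^{-o(1)}$ is retained.

Finally, go back from a pending arrow to the last exit before it, or to the root if there is none. The heads in between are not open. By (P2), the arrow lies in a ball of radius $O(1)$ about that exit or root. By (P1), each exit or root accounts for at most polylog pending arrows. So each incomplete tree has at least $\nu/\mathrm{polylog}$ exits. ∎

## 6. Stage 3: completing a 2-factor

Start with $G^*=\Gamma$, and let $F$ consist of the in-edges chosen in Stage 2. Its deficiency is at most $n^{1-6\delta}$. Divide the switches of $J$ into $n^\delta$ batches of size $n^{1-3\delta}$. While the deficiency $\Phi$ is positive, perform the following *phase*.

**Choose roots.** Take a maximal set of deficient vertices whose balls $B_r$ are disjoint. By (P1), it has at least $\Phi n^{-o(1)}$ members.

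If it has only one member, apply Lemmas 9 and 10 to that vertex. If the tree is complete, augment and end the phase. Otherwise, since $\Phi\ge2$, some vertex $v$ would remain deficient after the root gained an edge. Choose an exit $w\notin B_{2r+1}(v)$. Flip the path to $w$ and delete the old $F$-edge at $w$. The other end of that edge is now deficient, and its ball is disjoint from that of $v$. Use these two vertices as roots.

**Grow trees.** Apply Lemmas 9 and 10 to the roots. If at least half of the retained trees are complete, augment along all of these and end the phase. Otherwise we have $t\ge\max(2,\Phi n^{-o(1)})$ trees. Choose the same number of exits in each, with $n^{1-\delta-o(1)}$ exits in total.

**Use a batch.** Reveal the first ends of the switches in a fresh batch, one switch at a time. If $x$ and $x'$ are exits of two different unused trees, assign the switch to those trees and call them used.

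By (G), each newly revealed end is uniform among the vertices of $Z$ not yet revealed. At most $2n^{1-3\delta}$ exits are revealed during the batch. So, while at least $\max(2,t/2)$ trees are unused, each switch is assigned with conditional probability at least $n^{-2\delta-o(1)}$. We will have $t\le\Phi\le2n^{1-6\delta}$ throughout, whereas
$$n^{1-3\delta}\cdot n^{-2\delta-o(1)}\gg n^{1-6\delta}.$$
By the Chernoff bound, q.s. at least $t/2$ trees are used.

Now attach the whole batch to $G^*$, and update $F$ as follows.

* For each assigned switch, flip the paths to $x$ and $x'$, and add $aa'$.
* For each unassigned switch, add $xa$ and $x'a'$.
* Reveal the second ends one at a time. Add each edge $ay$ or $a'y'$ unless it closes a cycle.

The result is a partial factor of the enlarged working graph. Each assigned switch reduces the deficiency by 2, and each omitted edge increases it by 2.

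At most one value of a second end closes a cycle. So an edge is omitted with conditional probability at most $2/|Z|$. There are $2s$ second ends in all, so q.s. at most $\log n$ edges are ever omitted.

Apart from these omissions, each phase reduces $\Phi$ by at least $\max(2,\Phi n^{-o(1)})$. The deficiency therefore reaches zero after $n^{o(1)}$ phases, before the batches run out. The total time is $n^{1-\delta+o(1)}$.

Now $F$, together with the Stage 1 paths outside the attached switches, is a 2-factor of $G$.

## 7. Stage 4: merging the cycles

Fix $G^*$ and $F$ from now on. There are $h\ge|Z|/2-2s\ge n/\mathrm{polylog}$ pieces, each with two open ends. The unrevealed part of the gluing is uniform. So the remaining Stage 1 paths induce a uniform perfect matching $H$ on the $2h$ open vertices.

Expose $H$ edge by edge. When $j$ paths remain, the next edge closes a cycle with probability $1/(2j-1)$. Hence the 2-factor q.s. has at most $\log^2n$ cycles.

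Take $n^{4\delta}$ further switches from our family, outside $J$. Given $H$, their first ends form a uniform sequence of open vertices on distinct $H$-edges. Up to total variation distance $O(n^{8\delta}/h)$, these are independent uniform open vertices, independent of $H$. The procedure below makes formal sense for any such sequence, so we analyse it under this independent law.

### 7.1 Slots and trials

Cut each remaining Stage 1 path at its midpoint. This divides the 2-factor into $h$ *segments*, each containing one piece.

Condition only on the numbers of segments in the cycles. Represent the cycles by fixed oriented cycles of *slots*, and identify the 2-factor with this template uniformly at random. Every $H$ with these cycle lengths arises from equally many placements. So the segments occupy the slots in a uniform order, with independent uniform orientations.

We reveal this placement only as needed. A slot, and the piece in it, become *used* when revealed. There will be at most polylog used slots. The current 2-factor will always contain every unused segment intact.

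**A trial** starts from a chosen unused *root slot*.

1. Reveal its piece $Q_0$, and take an edge $uv$ of $Q_0$ by a fixed rule. Abort if $B_r(u)$ contains a cycle or meets a previously used piece.
2. In $F-uv$, grow trees from $u$ and $v$, starting with arrows other than $uv$. No arrow dies in the first $q$ generations. Apply Lemma 10 with $k=2$, taking $\mathcal U$ to be the previously used pieces. No other vertex is deficient, so both trees obtain $n^{1-\delta-o(1)}$ exits.
3. Among $n^{3\delta}$ fresh switches, find one whose first ends are exits of the two different trees. One exists q.s.
4. Reveal the slots of the pieces on the two paths to these exits.

The piece $Q_0$ is uniform among the unused pieces. By (P1), step 1 aborts with conditional probability at most $2(N_\circ+n^{o(1)})/h$. By Lemma 8, the total probability of an abort in polylog trials is at most $n^{-1+o(1)}$.

To *accept* a trial is to delete $uv$, flip the two paths and throw the switch. This gives another 2-factor. It deletes exactly one edge from each of $\ell$ previously unused segments, where $3\le\ell\le\ell_0$ and $\ell_0$ is polylog. It adds $\ell$ edges that join these segments cyclically.

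Steps 2 and 3 do not look at the unrevealed placement. So the $\ell-1$ non-root segments occupy uniform distinct unused slots, with independent uniform orientations.

**Lemma 11.** *Condition on the past, on steps 1–3, and on the set of slots in the trial. With probability at least $1/(2\ell-1)$, accepting the trial merges all current cycles that meet these slots into one cycle.*

*Proof.* Deleting one edge in each slot leaves $2\ell$ loose ends, a left and a right one in each slot. Let $P$ pair the two loose ends of each slot. Let $P'$ pair the loose ends joined by the remaining arcs of the current 2-factor. Both matchings are fixed by the conditioning.

The added edges form a matching $P''$ such that $P\cup P''$ is a single cycle. The $2^{\ell-1}(\ell-1)!$ placements of the non-root segments correspond bijectively to the matchings with this property. So $P''$ is uniform among these $\prod_{j=2}^\ell(2j-2)$ matchings.

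We count those for which $P'\cup P''$ is also a single cycle. Build $P''$ one pair at a time. When $2j\ge4$ points are unpaired, take the first of them. It must avoid only the other end of its path in $P\cup P''$ and the other end of its path in $P'\cup P''$. This leaves at least $2j-3$ choices. The required probability is therefore at least
$$\prod_{j=2}^\ell\frac{2j-3}{2j-2}\ge\prod_{j=2}^\ell\frac{2j-3}{2j-1}=\frac1{2\ell-1}.\qquad∎$$

### 7.2 Two passes

**First pass.** Call an original cycle *short* if it has fewer than $n^\delta$ slots. For each short cycle, perform a trial with its root slot on that cycle, and accept it.

With probability $1-n^{-1+\delta+o(1)}$, no non-root slot of these trials lies on a short cycle, and no two lie within distance $n^\delta$ on an original cycle. Assume this.

Every added edge has an end in a non-root slot. The arc from that end to the next deleted edge contains at least $n^\delta-1$ unused slots. A cycle with no added edge is an untouched original cycle, and so is not short. Thus every cycle now has at least $n^\delta-1$ unused slots. There are at most polylog cycles.

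**Second pass.** While there is more than one cycle, perform a trial with its root slot on a cycle that has the fewest unused slots. Accept it only if it meets at least two cycles and merges all the cycles it meets into one.

The first non-root slot lies on another cycle with probability at least $1/2$. By Lemma 11, each trial is accepted with conditional probability at least $1/(4\ell_0)$. So q.s. polylog trials leave a single cycle. They use only polylog slots, and cycles are only ever merged, so an unused root slot is always available. The supply of $n^\delta$ groups of fresh switches is also sufficient.

The final cycle is a Hamilton cycle of $G$.

Building the template and writing the output take $O(n)$ time. Each search takes $n^{1-\delta+o(1)}$ time. The effect of a trial on the cycles is computed from the used slots in polylog time. So the four stages take $O(n)$ time when they succeed, and we stop any run that exceeds this bound.

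The failure probabilities add up to $n^{-1+O(\delta)}$. This proves (2), and taking $\delta$ small proves Theorem 1. ∎

## 8. Proof of Corollary 2

The algorithm does not depend on $D$. So, to obtain a uniform bound for a family of degree sequences, it suffices that every sequence from the family has a subsequence satisfying the hypotheses of Theorem 1.

**Part 1.** Choose a uniform word in $[n]^{2m}$ in which every vertex occurs at least $k$ times, and read consecutive pairs as edges. Given its degrees, this is the configuration model. Conditioned on being simple, it is $G^{(k)}_{n,m}$.

For any $\lambda>0$, the degrees are distributed as independent Poisson$(\lambda)$ variables, each conditioned to be at least $k$, and then conditioned to have sum $2m$. Let $W_j$ count the admissible words of length $j$. Before the last conditioning, the sum equals $j$ with probability proportional to $W_j\lambda^j/j!$. This distribution is log-concave, being a convolution of log-concave distributions.

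Take
$$\lambda=\frac{(2m+1)W_{2m}}{W_{2m+1}}\le\frac{2m+1}{n}.$$
Then $2m$ is a mode. The variance is $O(n)$, so this mode has probability $\Omega(n^{-1/2})$.

By Poisson tail bounds and the Chernoff bound, q.s. the maximum degree is at most $\log n$, and every degree count is within $n^{2/3}$ of its truncated Poisson expectation. For such degrees the probability of being simple is bounded below. So the same statements hold q.s. in $G^{(k)}_{n,m}$.

Pass to a subsequence on which $\lambda$ converges. If the limit is 0, then $g(x)=x^k$. If the limit is $\lambda>0$, then $g'''(x)$ is proportional to
$$e^{\lambda x}\,\mathbb P\big(\mathrm{Poisson}(\lambda x)\ge k-3\big).$$
The second factor is 1 or a gamma distribution function with integer shape, and so is log-concave. Theorem 1 applies in both cases.

**Part 2.** Along a subsequence, the limit satisfies $g'''(x)=x^{k-3}(a+bx)$ with $a,b\ge0$. This is log-concave.

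**Part 3.** We use three standard facts.

* Given its vertex set and its number of edges, the $k$-core at a fixed time is uniform among graphs of minimum degree at least $k$.
* Whp every nonempty $k$-core of the process has at least $cn$ vertices [20].
* There is a constant $c_k$ such that whp $|\tau-c_kn/2|\le n^{2/3}$ [21].

By the first fact and part 1, at any fixed time $t=O(n)$, the probability that the core has at least $cn$ vertices and is not Hamiltonian is $O(n^{-1+\varepsilon'})$, for every $\varepsilon'>0$. With the second fact, this proves the statement for a prescribed time.

Now take $\varepsilon'<\min(\varepsilon,1/3)$, and sum over the times within $n^{2/3}+n^{1-\varepsilon}$ of $c_kn/2$. The sum is $o(1)$, and whp these times include all of $[\tau,\tau+n^{1-\varepsilon}]$. ∎
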